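# Braided hypersurfaces and non-Kähler symplectic Fano manifolds in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension at least 8 we construct infinitely many homotopy types of closed simply connected symplectic manifolds with $c_1=[\omega]$, none homotopy equivalent to a compact Kähler manifold. The previously known non-Kähler examples begin in dimension 12 and have infinite fundamental group. We also construct infinitely many non-isotopic symplectic hypersurfaces of degree 8 in $\mathbb{CP}^n$ for each $n\ge3$. The method is a symplectic version of the braided embeddings of Etnyre and Furukawa.

## 1. Introduction

A closed connected symplectic manifold $(M,\omega)$ is *symplectic Fano*, or positive monotone, if $c_1(M)=[\omega]$. Complex Fano manifolds are examples, and they form finitely many families in each dimension [KMM].

**Previous results.** In real dimension 4 every symplectic Fano manifold is a del Pezzo surface, by work of Gromov, McDuff, Taubes and Ohta–Ono (see [OO]). In dimension at least 12 there are non-Kähler examples, due to Reznikov [Re] and Fine–Panov [FP]. These come from twistor spaces of hyperbolic manifolds and have infinite fundamental group.

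Fine and Panov asked for the least dimension in which non-Kähler examples occur [FP, §1.5]. Dimensions 6, 8 and 10 have remained open; see [Ch, KW] and the recent account in [KSZ]. To my knowledge, no simply connected example of non-Kähler homotopy type was known in any dimension.

**New results.** Throughout, $R=\mathbb Z[1/2]$.

**Theorem A.** *For any integers $m_1,m_2,m_3$ there is a simply connected symplectic Fano 8-manifold $M$ with $b_2=2$, $c_1^4=12$ and*
$$H_3(M;R)\cong R/m_1R\oplus R/m_2R\oplus R/m_3R .$$
*Its Chern numbers do not depend on the $m_i$.*

**Corollary.** *For every $n\ge4$ there are infinitely many simply connected symplectic Fano $2n$-manifolds with equal Chern numbers and distinct homotopy types. None is homotopy equivalent to a compact Kähler manifold.*

*Proof.* Take $(m_1,m_2,m_3)=(0,1,p)$ with $p$ an odd prime, and multiply by $\mathbb{CP}^{n-4}$. The product has $H_3(\,\cdot\,;R)=R\oplus\mathbb Z/p$. Thus $b_3=1$, whereas compact Kähler manifolds have even $b_3$. ∎

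This settles dimensions 8 and 10. It also shows that the finiteness theorem of [KMM] fails symplectically, even for simply connected manifolds with fixed Chern numbers. Dimension 6 is not settled here.

The same construction applies to the symplectic isotopy problem in higher dimensions. A *symplectic hypersurface* is a closed symplectic submanifold of real codimension 2.

**Theorem B.** *Give $\mathbb{CP}^n$ the Fubini–Study form.*

1. *For every integer $m$ there is a connected symplectic hypersurface $X\subset\mathbb{CP}^3$ of degree 8 with $H_1(X;R)\cong R/mR$.*
2. *For every $n\geq 3$ there are infinitely many connected symplectic hypersurfaces of degree 8 in $\mathbb{CP}^n$ whose complements have distinct homotopy types.*

Li [Li, Remark 4.8] records that symplectic hypersurfaces of degree at most 3 in $\mathbb{CP}^3$ are diffeomorphic to complex ones, and that McLean constructed examples of large degree with $b_1>0$. What is new in Theorem B is the explicit low degree and the infinitude within one homology class.

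**Method.** Etnyre and Furukawa [EF, Theorems 3.1 and 4.1], building on Hilden, embed a cyclic branched cover of $Y$ in $Y\times\mathbb C$ as $\{z^k=s\}$. They show that shrinking the $\mathbb C$-direction makes the embedding contact, provided the branch locus is a positive contact submanifold. No condition on $s$ is needed away from its zeros.

Section 2 proves a symplectic version, with $z^k$ replaced by a homogeneous polynomial in several normal variables. It lets us smooth a singular Fano fourfold using any symplectic surface, in the appropriate homology class, inside its singular locus.

Section 3 constructs the surfaces. It generalizes Auroux's disconnected symplectic surfaces in $T^4$ [Gi, Proposition 9] and then braids their components together. Braiding symplectic surfaces, and detecting the result in a double cover, goes back to [FS, Sm, ADK].

## 2. Symplectic braided embeddings

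Let $(W,\Omega)$ be a Kähler manifold of complex dimension $n$, and let $L$ be a complex line bundle on it. Call a smooth section $\sigma$ of $L$ *positive* if $|\bar\partial\sigma|<|\partial\sigma|$ at each of its zeros.

At a zero, $|\partial\sigma|^2-|\bar\partial\sigma|^2$ is a positive multiple of $(i\,d\sigma\wedge d\bar\sigma\wedge\Omega^{n-1})/\Omega^n$. So, as in [Do], $\sigma$ is positive exactly when it vanishes transversely along a symplectic submanifold $X$ and induces the symplectic orientation on it. In that case
$$TX\oplus L|_X\cong TW|_X \tag{1}$$
as complex vector bundles.

**Lemma 1.** *Let $T\subset W$ be a compact complex submanifold. Let $F$ be a holomorphic section of a holomorphic line bundle $L$, with compact zero set and transverse to zero away from $T$. Suppose that near each point of $T$ there are holomorphic coordinates $(z,y)$ with $T=\{z=0\}$, and a holomorphic trivialization of $L$, in which $F$ is a homogeneous polynomial of degree at least 2 in $z$ alone.*

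*Let $\tilde s$ be a compactly supported smooth section of $L$. Suppose that $s=\tilde s|_T$ is positive, and that at each zero of $s$ the derivative $d\tilde s$ vanishes on the orthogonal complement of $TT$. Then $F-\varepsilon\tilde s$ is positive for all small $\varepsilon>0$.*

*Proof.* Suppose positivity fails at zeros $x_j$ of $F-\varepsilon_j\tilde s$, with $\varepsilon_j\to0$. These points lie in a compact set, so we may assume $x_j\to x$ with $F(x)=0$. In a holomorphic trivialization near $x$,
$$|dF-\varepsilon_j\partial\tilde s|\le\varepsilon_j|\bar\partial\tilde s|\quad\text{at }x_j. \tag{2}$$
Hence $dF(x_j)=O(\varepsilon_j)$, and so $x\in T$.

Use the given coordinates and trivialization. Euler's identity gives $F(x_j)=O(|z(x_j)|\,\varepsilon_j)$. Therefore $\tilde s(x_j)=F(x_j)/\varepsilon_j\to0$, and $s(x)=0$.

After passing to a subsequence, $dF(x_j)/\varepsilon_j$ converges to a covector $\xi$. It is a combination of the $dz_i$, so it annihilates $T_xT$. The covectors $\partial\tilde s(x)$ and $\bar\partial\tilde s(x)$ annihilate $(T_xT)^\perp$. Dividing (2) by $\varepsilon_j$ and passing to the limit gives
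$$|\xi|^2+|\partial s(x)|^2\le|\bar\partial s(x)|^2 .$$
This contradicts the positivity of $s$. ∎

Every positive $s$ has an extension of the required kind. Choose a tubular neighbourhood $\pi:U\to T$ with fibres orthogonal to $T$, identify $L|_U$ with $\pi^*(L|_T)$, and multiply $\pi^*s$ by a cutoff function.

**Lemma 2.** *Let $T\subset W$ be a compact smooth complex hypersurface with normal bundle $L_1$, and let $s$ be a positive section of $L_1^2$. Then the branched double cover $\{z\in L_1:z^2=s\}$ embeds in $W$ as a symplectic hypersurface homologous to $2[T]$.*

*Proof.* Let $F_1$ be the section of $\mathcal O(T)$ defining $T$. Identify $\mathcal O(T)|_U$ with $\pi^*L_1$. Then $(\pi,F_1)$ identifies a neighbourhood of $T$ with a disc bundle in $L_1$. Apply Lemma 1 to $F=F_1^2$ and the extension just described. For small $\varepsilon$ the zero set is $\{z^2=\varepsilon s\}$. ∎

**The ambient spaces.** For $k=1,2$, let $W_k$ be an open disc bundle of large fixed radius in $\mathcal O(2,2)\to\mathbb{CP}^k\times\mathbb{CP}^k$, with fibre coordinate $w$. We omit pullbacks from the base in the notation. Let $\omega$ be the product Fubini–Study form in the class $h=c_1(\mathcal O(1,1))$. For small $\eta>0$ the form
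$$\Omega_\eta=\omega+i\eta\,\partial\bar\partial|w|^2$$
is Kähler on $W_k$. It represents $h$ and restricts to $\omega$ on the zero section. Decreasing $\eta$ is equivalent to shrinking the fibres.

## 3. Braided surfaces in a product of two curves

### 3.1. Double covers

A branched double cover is specified by a $\mathbb Z/2$-valued character on the complement of the branch set that is nonzero on all meridians. A tilde denotes preimage in the cover. Write $H_*^-$ for the $(-1)$-eigenspace of the deck involution on $H_*(\,\cdot\,;R)$. Since 2 is invertible, passing to this eigenspace is exact. A quotient by a homology group means the quotient by its image.

We use four standard facts.

**(F1)** Suppose each component of a subcomplex $Z\subset X$ meets the branch set. Then $H_0^-(\tilde Z)=0$, so $H_1^-(\tilde X,\tilde Z)=H_1^-(\tilde X)/H_1^-(\tilde Z)$. If the cover is trivialized outside the interior of $Z$, excision identifies this group with $H_1(X,Z;R)$.

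**(F2)** Suppose $\tilde X$ is a fibre bundle with connected base and connected fibre, and the involution acts fibrewise. Then $H_1^-(\tilde X)$ is the module of monodromy coinvariants of $H_1^-(\text{fibre})$. Indeed, the anti-invariant part of the Serre spectral sequence has zero bottom row.

**(F3)** Replacing a cone on $\mathbb{RP}^3$ by the disc bundle $D^*S^2$ does not change $H_1(\,\cdot\,;R)$, by Mayer–Vietoris.

In particular, consider a positive transverse double point of a symplectic surface in a symplectic 4-manifold. It can be smoothed symplectically in a small ball: make the branches orthogonal [Go, Lemma 2.3] and use the model $z_1z_2=\varepsilon$. In the double cover, this replaces $w^2=z_1z_2$ by its Milnor fibre $D^*S^2$. So it does not change $H_1(\,\cdot\,;R)$ or $H_1^-$.

**(F4)** Let $B$ be a symplectic surface in a compact Kähler surface $T$, with $H_1(T;\mathbb Z)$ torsion-free. Suppose $B$ is Poincaré dual to $2c_1(L_1)$. Then every double cover branched along $B$ has the form $\{z^2=s\}$ for a positive section $s$ of $L_1^2$.

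To see this, take any section $s$ that cuts out $B$ with its orientation. The characters of the two covers differ by an element of $H^1(T;\mathbb Z/2)$. This is the reduction of the class of a map $g:T\to U(1)$. Replace $s$ by $gs$.

### 3.2. The construction

Put $S^1=\mathbb R/\mathbb Z$. Let $C,C'$ be closed connected oriented surfaces. Assign colours $\kappa_1,\dots,\kappa_4$ to the indices $1,\dots,4$, using exactly $r$ colours, where $r\in\{2,4\}$. A *configuration* consists of the following data.

- **(C1)** Disjoint annuli $A_1,\dots,A_4\subset C$ with coordinates $(b,\tau)\in[-1,1]\times S^1$. Their cores, oriented by $\tau$, sum to zero in $H_1(C;\mathbb Z)$. A smooth embedded arc $\ell$ passes through them in order and meets each exactly in $\{\tau=0\}$.
- **(C2)** Smooth maps $u_1,\dots,u_4:C\to S^1$ whose classes sum to zero in $H^1(C;\mathbb Z)$. They equal $\frac12$ on $\ell$, and
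$$u_j|_{A_i}=\begin{cases}\frac12+\tau&\text{if }\kappa_i\ne\kappa_j,\\[2pt] \frac12+(1-r)\tau&\text{if }\kappa_i=\kappa_j.\end{cases}$$
- **(C3)** Disjoint annuli $A'_1,\dots,A'_4\subset C'$ with coordinates $(a,t)\in[-1,1]\times S^1$ and homologous oriented cores, and a smooth map $\theta:C'\to S^1$ equal to $t$ on each $A_j'$.

Let $P=C\times S^1$, with circle coordinate $t$. Let $S_j\subset P$ be the graph of $u_j$. Define solid tori
$$\nu_i=\{|\tau-t|\le\tfrac14\}\subset A_i\times S^1,\qquad \nu=\textstyle\bigcup_i\nu_i .$$
By (C2), $S_j$ misses $\nu_i$ if $\kappa_i\neq\kappa_j$. Otherwise it meets $\nu_i$ in $r$ meridian discs, each a graph over the disc with coordinates $(b,\tau-t)$.

Put $\Pi=\{\pm\frac14,\pm\frac34\}$. Let $K_0\subset P$ be the closed 16-strand braid given in each $\nu_i$ by $\{b\in\Pi,\ \tau=t\}$. It bounds the eight *bands* $\{\frac14\le|b|\le\frac34,\ \tau=t\}$.

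The sixteen points of $K_0$ at $t=0$ lie on $\ell$. For $i=1,2,3$, let $\delta_i\subset\ell\times\{0\}$ be the subarc from the last of these points in $A_i$ to the first in $A_{i+1}$. Since $u_j=\frac12$ on $\ell$, these arcs miss every $S_j$. Thicken them to small disjoint balls $Q_i$, each the product of a disc in $C$ and a $t$-interval, missing every $S_j$ and meeting $K_0$ in two strands.

Given $\mathbf m=(m_1,m_2,m_3)$, let $K_{\mathbf m}$ be the closed braid obtained by inserting $m_i$ full twists of the two strands in $Q_i$.

Set $\Theta=\mathrm{id}\times\theta:C\times C'\to P$. We identify $C\times A_j'$ with $[-1,1]\times P$, so that $\Theta$ is the projection there. Define
$$\Gamma=\Theta^{-1}(K_{\mathbf m}),\qquad \Gamma'_j=\Pi\times S_j\subset C\times A'_j,\qquad \Gamma'=\textstyle\bigcup_j\Gamma'_j,\qquad N=\Gamma\cup\Gamma' .$$

The surface $\Gamma$ is locally the graph over $C'$ of a map factoring through $\theta$. Each component of $\Gamma_j'$ is the graph over $C$ of a map factoring through $u_j$. Orient these embedded surfaces by their projections to $C'$ and $C$ respectively.

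**Lemma 3.** *The surfaces $\Gamma$ and $\Gamma'$ are positively symplectic for every product symplectic form inducing the given orientations of $C$ and $C'$. They meet transversely and positively, and*
$$[N]=16[\mathrm{pt}\times C']+16[C\times\mathrm{pt}].$$

*Proof.* A map that factors through a 1-manifold pulls back every 2-form to zero. So a product form restricts on each graph to the pullback of the area form of its base. This proves the first claim.

At an intersection point, the tangent planes are graphs of linear maps $\alpha:TC\to TC'$ and $\beta:TC'\to TC$ of rank at most one. The intersection is transverse and positive if $\det(I-\alpha\beta)=1-\operatorname{tr}(\alpha\beta)$ is positive. The trace is the derivative of $u_j$ along a strand of $K_0$ of colour $\kappa_j$, which is $1-r$. So the determinant is $r>0$.

By (C1), $[K_{\mathbf m}]=16[\mathrm{pt}\times S^1]$. Pulling back Poincaré duals gives $[\Gamma]=16[\mathrm{pt}\times C']$.

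A component of $\Gamma'_j$ is the graph of a map of degree zero. Its class is $[C\times\mathrm{pt}]$ plus a term in $H_1(C)\otimes H_1(C')$ that depends linearly on the induced map $H_1(C)\to H_1(C')$. That map is $[u_j]$ times the class of the core of $A_j'$. By (C2) and (C3), these terms sum to zero. ∎

### 3.3. The double cover

We define four covers.

- $\tilde P_0\to P$ is branched along $K_0$. It is obtained by cutting two copies of $P$ along the bands and cross-gluing.
- $\tilde P_{\mathbf m}\to P$ is branched along $K_{\mathbf m}$ and agrees with $\tilde P_0$ outside the balls $Q_i$.
- $\Sigma'=\Theta^*\tilde P_{\mathbf m}$ is a double cover of $C\times C'$ branched along $\Gamma$.
- $\Sigma_N$ is a double cover of $C\times C'$ branched along $N$. It is obtained from $\Sigma'$ by cutting over the *slabs* $\{\frac14\le|a|\le\frac34\}\times S_j\subset C\times A_j'$, whose boundary is $\Gamma'$, and regluing by the deck involution.

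Let $\Lambda\cong R^{r-1}$ be the module of formal $R$-linear combinations of the colours with coefficient sum zero. Write $e_\kappa$ for the symbol of the colour $\kappa$.

**Proposition 4.** $H_1^-(\Sigma_N)\cong\Lambda\big/\big\langle m_i(e_{\kappa_{i+1}}-e_{\kappa_i}):i=1,2,3\big\rangle$.

*Proof.* Put $G_{\mathbf m}=H_1^-(\tilde P_{\mathbf m})/\sum_jH_1^-(\tilde S_j)$.

*Step 1: $H_1^-(\Sigma_N)\cong G_{\mathbf m}$.*

Choose a product collar of $S_j$ in $P$ in which $K_{\mathbf m}$ is a union of interval fibres. Its product with the $a$-interval is a neighbourhood $U_j=S_j\times D$ of $\Gamma_j'$, where $D$ is a disc. The $U_j$ are disjoint, and
$$N\cap U_j=\big((S_j\cap K_{\mathbf m})\times D\big)\cup\big(S_j\times\{\text{4 points}\}\big).$$

Over $U_j$, the cover $\Sigma'$ is $\tilde S_j\times D$. The cover $\Sigma_N$ there is the quotient of $\tilde S_j\times\tilde D$ by the diagonal involution, where $\tilde D\to D$ is branched at the four points. The anti-invariant homology of this quotient is $H_*^-(\tilde S_j)\otimes H^-_*(\tilde D)$. It vanishes in degrees 0 and 1, because both factors are connected.

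Outside $U=\bigcup U_j$ the two covers agree. By (F1) and excision,
$$H_1^-(\Sigma_N)=H_1^-(\Sigma_N,\Sigma_N|_U)=H_1^-(\Sigma',\Sigma'|_U)=H_1^-(\Sigma')\Big/\sum_jH_1^-(\tilde S_j).$$

The bundle $\Sigma'\to C'$ is the pullback of $\tilde P_{\mathbf m}\to S^1$ by $\theta$, which is surjective on $\pi_1$. By (F2), the natural map $H_1^-(\Sigma')\to H_1^-(\tilde P_{\mathbf m})$ is an isomorphism. It is compatible with the inclusions of the $\tilde S_j$, which proves Step 1.

*Step 2: $G_0\cong\Lambda$.*

The cover $\tilde\nu_i$ is the product of a connected surface with a circle. So $H_1^-(\tilde\nu_i)$ is carried by the preimage of a meridian disc contained in $S_i$. Hence $H_1^-(\tilde\nu)$ maps to zero in $G_0$.

The cover is trivialized outside $\nu$. Applying (F1) to $(P,\nu)$ and to $(S_j,S_j\cap\nu)$ gives
$$G_0=H_1(P,\nu;R)\Big/\sum_jH_1(S_j,S_j\cap\nu;R).$$

The boundary map from $H_1(P,\nu;R)$ onto the reduced group $\bar H_0(\nu;R)$ has kernel the image of $H_1(P;R)$. The map $t-u_1:P\to S^1$ is a trivial fibration with fibre $S_1$. It has degree $r$ on the core of $\nu_1$, and $r$ is a unit in $R$. So $H_1(P;R)$ is generated by $H_1(S_1;R)$ and that core, and the kernel maps to zero in $G_0$.

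The image of $H_1(S_j,S_j\cap\nu;R)$ in $\bar H_0(\nu;R)$ is spanned by the differences of tubes of colour $\kappa_j$. Thus the boundary map induces an isomorphism $G_0\cong\Lambda$.

*Step 3: the twists.*

The preimage of $\delta_i$ in $\tilde P_0$ is a circle $\lambda_i$, the difference of the two lifts of $\delta_i$. Its class is anti-invariant. Under Step 2 it maps to $\pm(e_{\kappa_{i+1}}-e_{\kappa_i})$.

The preimage $\tilde Q_i$ is a solid torus with core $\lambda_i$; let $\mu_i$ be its meridian. A full twist of the two strands lifts to the square of the Dehn twist about $\lambda_i$. So $\tilde P_{\mathbf m}$ is obtained from $P^\circ=\tilde P_0\setminus\bigcup\operatorname{int}\tilde Q_i$ by Dehn filling along the slopes $\mu_i\pm2m_i\lambda_i$.

Consider the band in $\nu_i$ that contains the initial point of $\delta_i$. Its preimage in $\tilde P_0$ is a torus. This torus meets $\lambda_i$ once, transversely, and misses the other two circles. Hence each $\mu_i$ is zero in $H_1(P^\circ)$.

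It follows, equivariantly, that
$$H_1(P^\circ)=H_1(\tilde P_0),\qquad H_1(\tilde P_{\mathbf m})=H_1(\tilde P_0)/\langle2m_i\lambda_i\rangle .$$
All the $\tilde S_j$ lie in $P^\circ$. Therefore $G_{\mathbf m}=G_0/\langle m_i\lambda_i\rangle$. ∎

## 4. Proof of Theorem A

### 4.1. A singular fourfold

Let $C=\{f=0\}\subset\mathbb{CP}^2$ be a smooth quartic curve. On $W=W_2$ consider the section
$$F=w^2-f(x)f(y)$$
of $L=\mathcal O(4,4)$, and let $Z=F^{-1}(0)$. We take the radius of $W$ large enough that $Z$ is compact.

The singular set of $Z$ is the surface $T=C\times C$ in the zero section. Near $T$, the functions $w,f(x),f(y)$ are normal coordinates, so $F$ has the form required by Lemma 1. The Kähler form restricts to a product form on $T$.

Let $V=\{\xi^2=f(x)\}$ be the double cover of $\mathbb{CP}^2$ branched along $C$. It is a del Pezzo surface of degree 2. Setting $w=\xi\xi'$ identifies $Z$ with the quotient of $V\times V$ by the diagonal involution. Thus $H^*(Z;R)$ is the invariant part of $H^*(V\times V;R)$. Consequently:

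- $H^*(Z;R)$ is torsion-free and concentrated in even degrees, and $b_2(Z)=2$.
- $H^*(Z;\mathbb Q)$ satisfies Poincaré duality.

Also, $V\times V$ is simply connected and the fixed set has real codimension 4. So $\pi_1(Z\setminus T)=\mathbb Z/2$, generated by a loop in any normal link $\mathbb{RP}^3$ of $T$.

### 4.2. The branch surface

We give a configuration with $C'=C$ and four distinct colours. The genus 3 surface $C$ consists of two four-holed spheres joined by four annuli $A_i$. Orient the cores as the boundary of the first four-holed sphere. Let $\ell$ pass back and forth through the annuli in order. This gives (C1).

The cores span a direct summand of $H_1(C;\mathbb Z)$, and the only relation among them is that their sum is zero. The periods prescribed for $u_j$ are $-3$ on the $j$-th core and $1$ on the others. They sum to zero, so they are realized by a class $[u_j]\in H^1(C;\mathbb Z)$. We may take $[u_4]=-[u_1]-[u_2]-[u_3]$.

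The set $\ell\cup\bigcup A_i$ is homotopy equivalent to the wedge of the four cores. So the maps prescribed on it by (C2) extend to smooth maps on $C$ in these classes.

For (C3), take four parallel annuli inside an annular neighbourhood of a nonseparating curve, and extend its angular coordinate to a map $\theta$.

Apply Section 3 and smooth the double points of $N$. This gives a symplectic surface $B\subset T$ of bidegree $(16,16)$, which is Poincaré dual to $c_1(L|_T)$. By Proposition 4 and (F3), there is a double cover $\Sigma\to T$ branched along $B$ with
$$H_1^-(\Sigma)\cong\bigoplus_{i=1}^3R/m_iR. \tag{3}$$
By (F4), $\Sigma=\{w^2=s\}\subset\mathcal O(2,2)|_T$ for a positive section $s$ of $L|_T$.

### 4.3. The symplectic manifold

Choose a tubular neighbourhood $\pi:U\to T$ in $W$ with fibres orthogonal to $T$. Identify $\mathcal O(1,0)$ and $\mathcal O(0,1)$ over $U$ with the pullbacks of their restrictions to $T$. After shrinking $U$, the map
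$$v=(v_0,v_1,v_2)=(w,f(x),f(y))$$
identifies it with a disc bundle in $(\mathcal O(2,2)\oplus\mathcal O(4,0)\oplus\mathcal O(0,4))|_T$. Here we use the norm $|v|^2=|v_0|^2+\frac12(|v_1|^2+|v_2|^2)$. The section $F$ becomes $q(v)=v_0^2-v_1v_2$, which is a sum of three squares in suitable unitary frames.

Put $\tilde s=\rho(|v|^2)\,\pi^*s$. The cutoff $\rho$ is non-increasing, equals 1 near 0, and vanishes near the boundary of $U$. For small $\varepsilon>0$, Lemma 1 shows that
$$M=\{F=\varepsilon\tilde s\}$$
is a closed symplectic 8-manifold in $(W,\Omega_\eta)$.

We have $c_1(W)=3h+2h$ and $c_1(L)=4h$. So (1) gives
$$c_1(M)=h|_M=[\Omega_\eta|_M].$$

Outside $U$ the manifold $M$ agrees with $Z$, so it has degree 2 over $\mathbb{CP}^2\times\mathbb{CP}^2$. Together with (1), this determines all its Chern numbers. In particular $c_1^4=2\binom42=12$.

### 4.4. Its topology

We define a map $c:M\to Z$. It is the identity outside $U$ and on the fibres of $\pi$ over $B$.

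Over a point of $T\setminus B$, choose unitary frames in which $q=z_1^2+z_2^2+z_3^2$ and $s$ is a positive real number. The coordinates $z$ are unique up to $O(3)$. Write $z=\alpha+i\beta$ with $\alpha,\beta\in\mathbb R^3$. The fibre of $M\cap U$ is given by
$$\alpha\cdot\beta=0,\qquad|\alpha|^2-|\beta|^2=\varepsilon s\,\rho(|\alpha|^2+|\beta|^2).$$
Since $\rho$ is non-increasing, $|\beta|$ determines $|\alpha|>0$ uniquely. So this fibre is a disc bundle over the 2-sphere $\{\beta=0\}$. Define
$$c(\alpha+i\beta)=\frac{|\beta|}{|\alpha|}\,\alpha+i\beta .$$

We have $|c(z)-z|=|\alpha|-|\beta|\le|\varepsilon\tilde s|^{1/2}$, so $c$ is continuous on all of $M$. It is a homeomorphism over $Z\setminus T$, an $S^2$-bundle over $T\setminus B$, and a bijection over $B$.

The $S^2$-bundle is the sphere bundle of the real 3-plane bundle $\{\beta=0\}$. This is the sum of the real line bundle $\{v_0^2\in\mathbb R_{\ge0}\,s\}$ and a plane bundle that $v_1$ maps isomorphically to $\mathcal O(4,0)$. So its orientation cover is $\Sigma|_{T\setminus B}$. Let $\mathcal R$ be the corresponding rank one local system of $R$-modules.

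*Homology.* By proper base change, $c_*R=R$. The only nonzero higher direct image is in degree 2, and it is the extension by zero of $\mathcal R$. Its cohomology is
$$H_c^*(T\setminus B;\mathcal R)=H^*(\Sigma,B;R)^-=H^*(\Sigma;R)^-.$$
The Leray spectral sequence therefore gives an exact sequence, with coefficients in $R$,
$$H^k(Z)\xrightarrow{c^*}H^k(M)\to H^{k-2}(\Sigma)^-\to H^{k+1}(Z)\xrightarrow{c^*}H^{k+1}(M).$$

It shows that $M$ is connected, that $b_2(M)=b_2(Z)=2$, and that $c^*$ is an isomorphism in degree 8. By Poincaré duality for $H^*(Z;\mathbb Q)$, the ring map $c^*$ is then rationally injective in every degree. Since $H^*(Z;R)$ is torsion-free, $c^*$ is injective over $R$.

As $H^5(Z;R)=0$, we obtain $H^5(M;R)\cong H^3(\Sigma;R)^-$. The deck involution of $\Sigma$ preserves orientation. Poincaré duality on $M$ and $\Sigma$, together with (3), now gives
$$H_3(M;R)\cong H_1^-(\Sigma)\cong\bigoplus_{i=1}^3R/m_iR .$$

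*Fundamental group.* The set $c^{-1}(T)$ is a union of submanifolds of codimensions 2 and 6 in $M$. So
$$\pi_1(M\setminus c^{-1}(T))=\pi_1(Z\setminus T)=\mathbb Z/2$$
surjects onto $\pi_1(M)$. Its generator can be chosen in a fibre of $M\cap U$ over $T\setminus B$. That fibre is a disc bundle over $S^2$, hence simply connected. Therefore $\pi_1(M)=1$. This proves Theorem A. ∎

## 5. Proof of Theorem B

### 5.1. Hypersurfaces in $\mathbb{CP}^3$

The Segre quadric in $\mathbb{CP}^3$ is $(\mathbb{CP}^1\times\mathbb{CP}^1,\omega)$, with normal bundle $\mathcal O(2,2)$. By the symplectic neighbourhood theorem and rescaling of the fibres, $(W_1,\Omega_\eta)$ embeds symplectically as a neighbourhood of this quadric for all small $\eta$. So it suffices to construct $X$ in $W_1$, homologous to four times the zero section.

Let $C=\mathbb C/\mathbb Z[i]$, with real coordinates $(x_1,x_2)$. Write it as $\{\xi^2=f(x)\}$ for a binary quartic $f$, with deck involution $-1$. The Kummer surface
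$$Z=\{w^2=f(x)f(y)\}\subset W_1$$
is the quotient of $C\times C$ by $\iota=-1$. Let $\phi:C\times C\to Z$ be the quotient map. It is a local biholomorphism away from the 16 fixed points, which map to the nodes of $Z$.

*A symmetric configuration.* Take $C'=C$, $r=2$ and
$$(\kappa_i)=(-1,1,1,-1),\qquad(d_i)=(-\tfrac38,-\tfrac18,\tfrac18,\tfrac38).$$
Let $A_i=A_i'=\{|x_1-d_i|\le\frac1{16}\}$, with coordinates
$$a=b=16(x_1-d_i),\qquad t=x_2,\qquad \tau=\kappa_ix_2 .$$
Let $\ell=\{x_2=0,\ |x_1|\le\frac7{16}\}$.

Define $\theta$ by precomposing $x_2$ with an odd smooth map of $C$ that radially collapses a tiny disc about each 2-torsion point and is the identity outside slightly larger discs. Put $u_j=\frac12-\kappa_j\theta$. Then (C1)–(C3) hold.

The involution $-1$ of $P$ preserves $K_0$, the union of the bands and each $S_j$. It exchanges $\nu_i$ with $\nu_{5-i}$, and $\delta_1$ with $\delta_3$. Insert $m$ twists in $Q_1$, their image in $Q_3=-Q_1$, and none in $Q_2$. Thus $\mathbf m=(m,0,-m)$. The surface $N$ is $\iota$-invariant and misses the fixed points. By Proposition 4, $H_1^-(\Sigma_N)\cong R/mR$.

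Lift $-1$ to the involution of $\tilde P_0$ that preserves each of the two cut copies of $P$. The modifications defining $\tilde P_{\mathbf m}$ and $\Sigma_N$ are equivariant and take place away from the fixed points. So $\iota$ lifts to an involution of $\Sigma_N$ that fixes both points over each fixed point. Hence $\Sigma_N/\iota\to Z$ is a double cover branched only along $\phi(N)$.

The isomorphisms in Proposition 4 are equivariant for this lift. Since $\kappa_{5-i}=\kappa_i$, it acts trivially on $\Lambda$, and so on $H_1^-(\Sigma_N)$. It acts by $-1$ on the deck-invariant summand $H_1(C\times C;R)$. Therefore
$$H_1(\Sigma_N/\iota;R)=H_1(\Sigma_N;R)^\iota\cong R/mR. \tag{4}$$

*The surface $\phi(N)$ is symplectic.* The form $\phi^*\omega$ is a sum of forms pulled back from the two factors, each positive except at the 2-torsion points. As in Lemma 3, it is positive on $\Gamma$ and $\Gamma'$ except over the 2-torsion points of their respective bases.

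Near those points $\theta$ and the $u_j$ are constant. So there $\Gamma$ and $\Gamma'$ are complex curves, on which $\phi^*\Omega_\eta$ is positive for every small $\eta>0$. On the remaining compact parts, $\phi^*\Omega_\eta$ is positive for small $\eta$ by continuity. Fix such an $\eta$.

Smooth the double points of $\phi(N)$ to obtain a symplectic surface $B$ in the smooth part of $Z$. The class $\phi^*h$ has bidegree $(2,2)$, and $\phi^*$ is injective on rational cohomology. By Lemma 3, the class dual to $B$ in $H^2(Z;\mathbb Q)$ is $8h$.

*The hypersurface.* Perturb $f(x)f(y)$ slightly to a generic form of bidegree $(4,4)$. This replaces $Z$ by a smooth K3 surface $Y\subset W_1$, whose normal bundle has first Chern class $4h$.

There is a map $Y\to Z$ collapsing the 16 vanishing spheres. It is homotopic in $W_1$ to the inclusion. Outside small neighbourhoods of the nodes it is a diffeomorphism $C^1$-close to the identity. Hence $B$ pulls back to a symplectic surface $B_Y\subset Y$ dual to $8h$. This equality holds integrally because $H^2(Y;\mathbb Z)$ is torsion-free.

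Our double cover pulls back to a connected double cover $X\to Y$ branched along $B_Y$. It differs from $\Sigma_N/\iota$ by replacing cones on $\mathbb{RP}^3$ with copies of $D^*S^2$. By (F3) and (4), $H_1(X;R)\cong R/mR$.

By (F4) and Lemma 2, $X$ embeds symplectically in $W_1$ in the class $2[Y]$. This is four times the class of the quadric, so $X$ has degree 8 in $\mathbb{CP}^3$. This proves part 1.

### 5.2. Higher dimensions

Let $X\subset\mathbb{CP}^n$ be a connected symplectic hypersurface of degree 8. Choose a positive section $s$ of $\mathcal O(8)$ defining it, and regard $s$ as a continuous homogeneous function on $\mathbb C^{n+1}$.

The group $H_1(\mathbb{CP}^n\setminus X;\mathbb Z)=\mathbb Z/8$ is generated by a meridian. So $\Phi(X)=\{s=1\}$ is the universal abelian cover of the complement. Its cohomology is finitely generated and is a homotopy invariant of the complement.

Take $X\subset\mathbb{CP}^3$ from part 1, with $m=p$ an odd prime. The map $H_2(X;R)\to H_2(\mathbb{CP}^3;R)$ is onto, because the degree is a unit in $R$. Hence
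$$H^4(\mathbb{CP}^3\setminus X;R)\cong H_2(\mathbb{CP}^3,X;R)\cong H_1(X;R)=\mathbb Z/p .$$
By transfer, $H^4(\Phi(X);R)$ has $p$-torsion.

Now suppose $X\subset\mathbb{CP}^n$ is given. Apply Lemma 1 in $\mathbb{CP}^{n+1}$, with coordinates $[x:z]$, to $F=z^8$ and to $\tilde s=s(x)$ cut off near $[0:1]$. For small $\varepsilon$ we obtain a connected symplectic hypersurface of degree 8,
$$X'=\{z^8=\varepsilon s(x)\},\qquad\text{with}\qquad\Phi(X')\cong\{\varepsilon s(x)=1+z^8\}.$$

We use the Thom–Sebastiani argument. Project $\Phi(X')$ to the $z$-plane. Away from the roots of $1+z^8$, homogeneity makes this a fibre bundle with fibre $\Phi(X)$. The set $\{|1+z^8|\le\frac12\}$ consists of eight discs. The preimage of each is homeomorphic to the star-shaped set $\{|\varepsilon s|\le\frac12\}$, so it is contractible.

Retract the plane onto these discs together with the segments joining them to 0. This shows that $\Phi(X')$ is homotopy equivalent to $\Phi(X)$ with eight cones attached, that is, to a wedge of seven suspensions of $\Phi(X)$.

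By induction, for each $n\ge3$ and each odd prime $p$ there is a connected symplectic hypersurface of degree 8 in $\mathbb{CP}^n$ for which $H^{n+1}(\Phi;R)$ has $p$-torsion. A finitely generated $R$-module has torsion at only finitely many primes. So infinitely many homotopy types of complements occur. ∎
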